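\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Qal}{\overline{\mathbb{Q}}}
\newcommand{\Fal}{\overline{\mathbb{F}}_p}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\trdeg}{trdeg}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
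\newtheorem{remark}[theorem]{Remark}

\title{Reducible abelian integrals in families of genus two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $A\to S$ be a family of abelian surfaces over a curve, with generic endomorphism ring $\Z$, and let $\omega$ be a non-zero family of holomorphic differentials on it, all defined over $\Qal$. We prove that $\omega_s$ is the pullback of a differential on an elliptic curve for only finitely many $s\in S(\C)$, although $A_s$ may split for infinitely many $s$. The Zilber--Pink theorem for curves in $\mathcal{A}_2$ accounts for the fibers whose elliptic factors are isogenous or have complex multiplication, and we treat all the others. As a consequence, a Hodge generic curve in $\mathcal{M}_2$ defined over $\Qal$ meets the union of the arithmetic Teichm\"uller curves of the stratum $\mathcal{H}(2)$ in a finite set.
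\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

Let $S$ be a smooth irreducible curve, let $A\to S$ be an abelian scheme of relative dimension $2$, and let $\omega$ be a non-zero section of its Hodge bundle, all defined over $\Qal$. Each $s\in S(\C)$ then gives an abelian surface $A_s$ with a holomorphic differential $\omega_s$. The basic example is the Jacobian of a family of genus two curves $y^2=f(x,s)$, with $\omega_s=(a(s)x+b(s))\,dx/y$.

\begin{definition}
A non-zero holomorphic differential on a complex abelian surface is \emph{reducible} if it is the pullback of a differential under a homomorphism to an elliptic curve. Equivalently, it restricts to zero on some elliptic curve in the surface.
\end{definition}

In the example, this means that a substitution, rational in $x$ and $y$, turns $\int\omega_s$ into an elliptic integral of the first kind. Such reductions have been studied since Legendre and Jacobi; see \cite[Chapter XI]{Kra03}. Our main result is that a family contains only finitely many of them.

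\begin{theorem}\label{thm:main}
Suppose that the geometric generic fiber of $A\to S$ has endomorphism ring $\Z$. Then $\omega_s$ is reducible for only finitely many $s\in S(\C)$.
\end{theorem}

For instance, $x^5+x+s$ has Galois group $S_5$ over $\Qal(s)$, so by \cite{Zar00} the theorem applies to
$$\int\frac{dx}{\sqrt{x^5+x+s}}.$$
We may also apply it, after a finite base change, to the six differentials having a double zero at a Weierstrass point. This gives the following statement about the Teichm\"uller curves $W_D\to\mathcal{M}_2$ of \cite{McM05}.

\begin{corollary}
Let $C\subseteq\mathcal{M}_2$ be an irreducible curve over $\Qal$ whose geometric generic Jacobian has endomorphism ring $\Z$. Then only finitely many points of $C$ correspond to covers of an elliptic curve with a single ramification point. In other words, $C$ meets $\bigcup_n W_{n^2}$ in a finite set.
\end{corollary}

The analogous question for integration in elementary terms is Davenport's problem, which was solved over $\Qal$ by Masser and Zannier \cite{MZ20}. Pila and Tsimerman \cite{PT22} gave a decision procedure for integration in terms of elliptic integrals, and they connected the integrability of regular differentials in a pencil with unlikely intersections. Their notion allows sums of elliptic integrals, and in genus two it holds on every split fiber. Here we ask for a single elliptic integral.

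For a Hodge generic curve in $\mathcal{A}_g$ with $g\geq3$, a non-simple fiber is already an unlikely intersection, so the analogue of Theorem \ref{thm:main} falls under the Zilber--Pink conjecture. Genus two is different. The non-simple surfaces form countably many divisors in $\mathcal{A}_2$, and the second condition needed for finiteness comes from $\omega$. The intersection is unlikely only in the projectivized Hodge bundle, which is not a mixed Shimura variety. The part of Theorem \ref{thm:main} that is unlikely already in $\mathcal{A}_2$ is covered by two recent preprints.

\begin{theorem}[\cite{OAI26a,OAI26b}]\label{thm:zp}
A Hodge generic irreducible curve in $\mathcal{A}_2$, defined over $\Qal$, has only finitely many points whose abelian surface is isogenous to the square of an elliptic curve, or to a product of two elliptic curves at least one of which has complex multiplication.
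\end{theorem}

For curves with a totally multiplicative degeneration this was proved earlier by Daw and Orr \cite{DO23}. What remains is the following theorem, whose proof does not use Theorem \ref{thm:zp}.

\begin{theorem}\label{thm:split}
Under the hypothesis of Theorem \ref{thm:main}, the set
$$\RR=\{s\in S(\C):\ \omega_s\text{ is reducible and }\End(A_s)\otimes\Q\cong\Q\times\Q\}$$
is finite.
\end{theorem}

We know of no earlier finiteness result for these points. They are typical intersections in $\mathcal{A}_2$, so the Zilber--Pink conjecture makes no assertion about them. (We have not seen the text of the recent preprint \cite{OAI26d} on that conjecture, and we do not use it.)

Let us sketch the proof. A point $s\in\RR$ has a degree $d$ over $\Q$ and a height $h$, and the elliptic curves in $A_s$ have a common degree $n$. We follow the strategy of Pila and Zannier \cite{PZ08}. Point counting gives $d\ll_\eps(ndh)^\eps$, and the period theorem of Gaudron and R\'emond \cite{GR14} gives $n\ll d(h+\log d)$. It therefore suffices to prove that $dh=o(n)$.

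To do so we fix $s_0\in\RR$ and write $dh$ as a sum of local proximities of $s$ to $s_0$. If the two points meet modulo a prime above $p$, then their projectors act on the same reduction and fix the same differential. The resulting congruence for the trace of their product forces $p\ll n$, and gives $h\ll n$. Two further steps are needed. First, for large $p$ only a bounded number of conjugates of $s$ can be close to $s_0$; this is our main estimate, and it gives $dh\ll n$. Second, a sieve based on Chebotarev's theorem shows that only $o(n/\log n)$ primes occur.

The comparison of a moving fiber with a fixed smooth fiber having extra endomorphisms goes back to Beukers \cite{Beu93} and Andr\'e \cite{And95}. Integral traces at the places of proximity are used, together with $G$-functions, in \cite{DOP25,OAI26c,Pap26}. Our bound on the primes is of the same nature as those in \cite{GZ85} for singular moduli and in \cite{BM10} for Teichm\"uller curves. The main estimate uses the determinant method of Bombieri and Pila \cite{BP89}, $p$-adically as in \cite{HB02}, and with a finite projection of an analytic set as in \cite{BN17}.

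\begin{remark}
Some hypothesis on the generic fiber is necessary: on the square of an elliptic curve, $dz_1+s\,dz_2$ is reducible for every $s\in\Q$. We do not treat families with additional generic endomorphisms, nor the curves $W_D$ with $D$ not a square.
\end{remark}

The constants implied by $\ll$ and $O(\cdot)$ depend on the family, on the choices fixed in Section \ref{sec:prelim}, and on any parameter shown as a subscript. They do not depend on $s$ or on $p$. The valuation $v$ on $\C_p$ satisfies $v(p)=1$, and $|a|=p^{-v(a)}$. We put $\C_\infty=\C$.

\section{Preliminaries}\label{sec:prelim}

Reducibility is invariant under isogenies, and we may remove finitely many points from $S$ or pass to a finite cover. So we assume that $S$ is affine, that $A$ has a principal polarization $L$ and a full level $12$ structure, and that $\omega$ vanishes nowhere. We also assume that some fiber is not simple, since otherwise there is nothing to prove. Then the map $S\to\mathcal{A}_2$ is non-constant. Its image is Hodge generic, because an abelian surface with endomorphism ring $\Z$ has Mumford--Tate group $\mathrm{GSp}_4$.

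\subsection{Elliptic subgroups}\label{sec:ell}
Let $s\in\RR$. Let $E_s'\subset A_s$ be the elliptic subgroup on which $\omega_s$ vanishes, and let $E_s$ be its orthogonal complement. The two curves have the same degree $n=n(s)$ with respect to $L$; see \cite[Sections 5.3 and 12.1]{BL04}. Let $e_s\in\End(A_s)\otimes\Q$ be the projector onto $E_s$ along $E_s'$, and put $u_s=ne_s$. Then $u_s$ is an endomorphism, it is fixed by the Rosati involution $\dagger$, and
\begin{equation}\label{eq:eigen}
u_s^2=nu_s,\qquad u_s^*\omega_s=n\omega_s.
\end{equation}
Write $\Lambda,\Lambda_1,\Lambda_2$ for the period lattices of $A_s,E_s,E_s'$. As $\Lambda$ is unimodular, $\Lambda/(\Lambda_1\oplus\Lambda_2)$ is the graph of an isomorphism
\begin{equation}\label{eq:glue}
n^{-1}\Lambda_1/\Lambda_1\longrightarrow n^{-1}\Lambda_2/\Lambda_2.
\end{equation}
In particular, $n$ is the exact denominator of $e_s$ acting on $\Lambda$.

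The points with a given value of $n$ map to the Humbert surface of discriminant $n^2$, which is defined over $\Q$ and does not contain the image of $S$. Hence they are algebraic and finite in number, and Theorem \ref{thm:split} amounts to saying that $n$ is bounded on $\RR$.

We may suppose that $\RR$ is non-empty. Fix $s_0\in\RR$ and write $n_0,e_0,u_0$ for its invariants. Let $k\subset\C$ be a number field over which all the data are defined, including $s_0$, $u_0$ and the points at infinity of $S$. The set $\RR$ and the function $n$ are invariant under $\Gal(\Qal/k)$. We put $d=d(s)=[k(s):\Q]$.

\subsection{Periods}
Let $t\in k(S)$ be a local parameter at $s_0$, let $H=H^1_{\mathrm{dR}}(A_{s_0}/k)$, and let $\nabla$ be the Gauss--Manin connection. Define
$$w(t)=\sum_{j\geq0}\omega^{(j)}\frac{t^j}{j!}\in H[[t]],\qquad \omega^{(j)}=(\nabla_{d/dt}^j\omega)(s_0).$$
For complex $s$ near $s_0$, the vector $w(t(s))$ is the parallel transport of $\omega_s$ to $s_0$. Up to a constant linear change of coordinates, it is the vector of the four periods of $\omega_s$.

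\begin{lemma}\label{lem:trans}
The four periods of $\omega$ satisfy no non-trivial homogeneous polynomial relation on any disc in $S(\C)$. The four coordinates of $w(t)$ satisfy no such relation over any extension field of $k$.
\end{lemma}

\begin{proof}
The connected algebraic monodromy group is a normal subgroup of $\mathrm{Sp}_4$ by \cite[Theorem 1]{And92}. It is non-trivial because the family is not isotrivial, so it equals $\mathrm{Sp}_4$. By analytic continuation, the Zariski closure in $\PP^3$ of the image of a disc under the periods is stable under monodromy. As $\mathrm{Sp}_4$ acts transitively on $\PP^3$, this closure is $\PP^3$. It follows that the monomials of any given degree in the coordinates of $w(t)$ are linearly independent over $k$, and hence over any extension of $k$.
\end{proof}

In particular, we can fix $r$ such that $\omega^{(0)},\ldots,\omega^{(r)}$ span $H$. We also fix a non-zero linear form $\varphi_0$ on $H$ that vanishes on the image of $e_0^*$. The series $\varphi_0(w(t))$ is non-zero, of order at most $r$.

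\subsection{Discs and heights}\label{sec:discs}
Fix a finite set $P$ of primes, containing those that are at most $2r$, divide $6n_0$, or ramify in $k$. Let $\OO$ be the ring of integers of $k$ with the primes in $P$ inverted. We take $P$ so large that the following hold.
\begin{itemize}
\item The smooth compactification $\overline S$ of $S$ has a smooth projective model over $\OO$, whose completion along $s_0$ has ring of functions $\OO[[t]]$.
\item Near the section $s_0$, the family extends to a principally polarized abelian scheme, and $\omega$ extends to a nowhere vanishing section of its Hodge bundle.
\item The de Rham lattice $H_\OO\subset H$, which contains all the $\omega^{(j)}$, is free and is generated by $\omega^{(0)},\ldots,\omega^{(r)}$. We use a basis of $H_\OO$ to identify $H$ with $k^4$.
\item The form $\varphi_0$ has coefficients in $\OO$, and the first non-zero coefficient of $\varphi_0(w(t))$ is a unit.
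\end{itemize}

For every $p\leq\infty$ and every embedding $\iota:k\to\C_p$ we choose an open disc $U_\iota\subset S(\C_p)$ with center $s_0$ and coordinate $t$. For finite $p$, let $W\subset\C_p$ be the ring of Witt vectors of $\Fal$. If $p\notin P$, then $U_\iota$ is the residue disc $v(t)>0$; in this case we put $x=t$ and $F=W[1/p]$. For $p\in P\cup\{\infty\}$ we take a small disc, which we will shrink finitely many times.

Let $p\in P$. A small disc around $s_0$ maps into a single residue class of a toroidal compactification of the moduli space with level $3$ or $4$, chosen prime to $p$ \cite[Chapter IV]{FC90}. So we may assume that $U_\iota=\{v(x)>0\}$, where $x$ is a constant multiple of $t$, and that the family over $U_\iota$ comes from a semi-abelian scheme over $\OO_F[[x]]$, where $F$ is a finite extension of $W[1/p]$. After shrinking the disc, a constant multiple of $\omega$ is a nowhere vanishing section of its Hodge bundle.

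We call $U_\iota$ \emph{good} if the scheme over $\OO_F[[x]]$ is abelian, which is always the case for $p\notin P$. We then write $\bar A$ for its closed fiber, and we use bars for reductions to $\bar A$. By a point of $\RR$ in $U_\iota$ we mean a point $\sigma(s)\in U_\iota$, where $s\in\RR$ and $\sigma:k(s)\to\C_p$ extends $\iota$.

For $s\in S(\Qal)\setminus\{s_0\}$ and $\sigma:k(s)\to\C_p$, put $\lambda_\sigma(s)=-\log|t(\sigma(s))|$ if $\sigma(s)\in U_{\sigma|_k}$, and $\lambda_\sigma(s)=0$ otherwise. These are local heights for the divisor $(s_0)$. So, if $h=h(s)\geq1$ is a Weil height on $\overline S$ for this ample divisor, then
\begin{equation}\label{eq:height}
dh=\sum_{p\leq\infty}\ \sum_{\sigma:k(s)\to\C_p}\lambda_\sigma(s)+O(d).
\end{equation}
The stable Faltings height satisfies $h_{\mathrm{Fal}}(A_s)\ll h(s)$; see \cite[Section V.4]{FC90}.

\subsection{Crystalline cohomology}
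For $p\notin P$ we identify $H_W=H_\OO\otimes_\iota W$ with $H^1_{\mathrm{cris}}(\bar A/W)$, so that the endomorphisms of $\bar A$ act on $H_W$.

\begin{lemma}\label{lem:cris}
Let $s\neq s_0$ be a point of $\RR$ in a good disc, with $v(x(s))>1/(p-1)$.
\begin{enumerate}
\item If $\bar e_s=\bar e_0$, then $\varphi_0(w(t(s)))=0$.
\item If $p\notin P$, then $w(t(s))\in H_W\otimes\C_p$ is fixed by $\bar e_s^{\,*}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\OO'$ be the ring of integers of a finite extension of $F$ over which $s$ and $u_s$ are defined. Let $I\subset\OO'$ be an ideal containing $x(s)$ and generated by an element of valuation greater than $1/(p-1)$. Then $I$ has topologically nilpotent divided powers, and $A_s$ and $A_{s_0}$ have the same reduction $A_I$ modulo $I$. The de Rham cohomology of each is identified with $H^1_{\mathrm{cris}}(A_I/\OO')$, compatibly with endomorphisms. The resulting isomorphism between them is given by the Taylor series of $\nabla$ \cite[Sections 6 and 7]{BO78}, so it sends $\omega_s$ to $w(t(s))$. Recall also that $\End(A_I)\to\End(\bar A)$ is injective, by rigidity.

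For (1), take $I=(x(s))$. Then $n_0u_s=nu_0$ in $\End(A_I)$, so $e_0^*$ fixes $w(t(s))$ by \eqref{eq:eigen}. For (2), take $I=(p,t(s))$. Then $A_I=\bar A\otimes_{\Fal}\OO'/I$, and $u_s$ reduces to $\bar u_s\otimes1$. The claim follows from \eqref{eq:eigen} and base change in crystalline cohomology.
\end{proof}

\section{O-minimality and definable sets}

Definability refers to the o-minimal structure $\R_{\mathrm{an,exp}}$ \cite{vdDM94}. We need the following form of the Pila--Wilkie theorem.

\begin{proposition}[{\cite[Corollary 7.2]{HP16}}]\label{prop:hp}
Let $Z\subseteq\R^a\times\R^b$ be definable and let $\eps>0$. There is $c>0$ such that the following holds for all $T\geq1$. Suppose that more than $cT^\eps$ points $y\in\R^b$ satisfy $(q,y)\in Z$ for some $q\in\Q^a$ whose coordinates have height at most $T$. Then there is a continuous path in $Z$ whose projection to $\R^a$ is semi-algebraic and whose projection to $\R^b$ is non-constant.
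\end{proposition}

\begin{lemma}\label{lem:count}
For every $\eps>0$ and every $s\in\RR$, we have $d\ll_\eps(ndh)^\eps$.
\end{lemma}

\begin{proof}
Cover $S(\C)$ by finitely many small relatively compact discs and small sectors at the points at infinity. On each such set $V$, choose a flat symplectic basis $\gamma_1,\ldots,\gamma_4$ of the integral homology, and let $\Pi=(\int_{\gamma_i}\omega)_i:V\to\C^4$. Consider a sector, with local parameter $y\in k(S)$ at its vertex. The connection is regular singular there, and its monodromy is unipotent because of the level structure. So $\Pi$ is a polynomial in $\log y$ with meromorphic coefficients. Thus $\Pi$ is definable on every $V$.

The norms attached to the Riemann form satisfy $\|\gamma_i\|^2\ll1$ on a disc and $\|\gamma_i\|^2\ll1+|\log|y||$ on a sector \cite[Theorem 6.6]{Sch73}. By Liouville's inequality, $\|\gamma_i\|^2\ll dh$ at every conjugate $s'\in V$ of $s$ over $k$. The endomorphism $n-u_{s'}$ has rank $2$ on homology and operator norm $n$, and $\omega_{s'}$ has zero periods on its image. The entries of its matrix are, up to sign, the symplectic products of the $(n-u_{s'})\gamma_i$ with the $\gamma_j$. We therefore obtain $a,b\in\Z^4$, with entries $O(ndh)$, such that $(a,b,s')$ lies in the definable set
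$$Z=\{(a,b,z)\in\R^4\times\R^4\times V:\ a\wedge b\neq0,\ a\cdot\Pi(z)=b\cdot\Pi(z)=0\}.$$

Suppose that $Z$ contains a path as in Proposition \ref{prop:hp}. Along it, $(a,b)$ stays in a complex algebraic set of dimension at most one. The lines $a\cdot X=b\cdot X=0$ of $\PP^3(\C)$ then lie in an algebraic surface. So a non-zero homogeneous polynomial vanishes at $\Pi(z)$ for uncountably many $z\in V$, and hence for all $z\in V$. This contradicts Lemma \ref{lem:trans}. Therefore each $V$ contains $O_\eps((ndh)^\eps)$ conjugates of $s$.
\end{proof}

\section{The main estimate}

We now prove a $p$-adic counterpart of Lemma \ref{lem:count}. The radius of the disc is at most a fixed negative power of the height, and this allows a bound that is independent of both the height and $p$.

\begin{proposition}\label{prop:main}
For every integer $\kappa\geq1$ there is a constant $C$ with the following property. Let $p\geq C$ be a prime and fix an embedding $k\to\C_p$. Let $M_1,\ldots,M_6$ be $4\times4$ matrices over $\C_p$ whose entries have valuation at least $-\kappa$, and write $M(z)=\sum_l z_lM_l$. Suppose that the pairs $(t_i,z^{(i)})\in\C_p\times\Z^6$, for $i=1,\ldots,N$, satisfy:
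\begin{enumerate}
\item $v(t_i)\geq1/\kappa$, and $v(t_i-t_j)\leq\kappa$ for $i\neq j$;
\item the entries of $z^{(i)}$ lie between $-p^\kappa$ and $p^\kappa$;
\item $M(z^{(i)})$ is an idempotent of trace $2$ that fixes $w(t_i)$.
\end{enumerate}
Then $N\leq C$.
\end{proposition}

Suppose that the proposition is false. Then there is a sequence of such data, indexed by $\nu$, with $p_\nu\to\infty$ and $N_\nu\to\infty$. We first pass to a limit.

Fix a non-principal ultrafilter on the indices. Consider the ring of sequences $a=(a_\nu)\in\prod_\nu\C_{p_\nu}$ whose valuations are bounded below, and let $v(a)\in\R\cup\{\infty\}$ be the limit of $v(a_\nu)$ along the ultrafilter. The quotient by the ideal $\{v=\infty\}$ is a field with a non-trivial real valuation. Let $\Omega$ be the completion of an algebraic closure of its completion. The given embeddings make $k$ a trivially valued subfield of $\Omega$, so that $w(t)$ converges for all $t\in\Omega$ with $v(t)>0$.

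Taking classes, we obtain matrices $M_l$ over $\Omega$ and, for every $i\geq1$, a pair $(t_i,z^{(i)})\in\Omega\times\Omega^6$. By (1), the $t_i$ are pairwise distinct. For large $\nu$, the terms of index at least $J$ in the series $w(t_{i,\nu})$ have valuation at least
$$J\left(\frac1\kappa-\frac1{p_\nu-1}\right)\geq\frac{J}{2\kappa}.$$
Hence $w(t_i)$ is the class of the sequence $(w(t_{i,\nu}))_\nu$, and (3) holds in $\Omega$.

Choose $\varpi\in\Omega$ with $v(\varpi)=1/(2\kappa)$. In the Tate algebra $\mathcal{T}=\Omega\langle X_0,\ldots,X_6\rangle$, put $t=\varpi X_0$ and $z_l=X_l/\varpi$ for $l=1,\ldots,6$. Then $w(t)\in\mathcal{T}^4$, and our pairs become points $x_i$ all of whose $X$-coordinates have valuation at least $1/(2\kappa)$. Since $\mathcal{T}$ is noetherian, we may choose an infinite set $\mathcal{I}$ of indices for which the ideal
$$\mathfrak{a}=\{f\in\mathcal{T}: f(x_i)=0\text{ for all }i\in\mathcal{I}\}$$
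is maximal among ideals of this form. If a product vanishes on $\mathcal{I}$, then one factor vanishes on an infinite subset, and so lies in $\mathfrak{a}$. Thus $B=\mathcal{T}/\mathfrak{a}$ is an affinoid domain. It has dimension $\delta\geq1$, the element $t\in B$ is not constant, and in $B$ we have
\begin{equation}\label{eq:relations}
M(z)^2=M(z),\qquad \Tr M(z)=2,\qquad M(z)w(t)=w(t).
\end{equation}

\begin{lemma}\label{lem:det}
In the fraction field of $B$, we have $\trdeg_\Omega\Omega(z_1,\ldots,z_6)\leq\delta$.
\end{lemma}

\begin{proof}
Suppose, after reordering, that $z_1,\ldots,z_{\delta+1}$ are algebraically independent. Let $D$ be large. The $\mu=D^{\delta+1}$ monomials $X^\alpha$ in $X_1,\ldots,X_{\delta+1}$ with all exponents less than $D$ are linearly independent as functions on the $x_i$, $i\in\mathcal{I}$. So there are $\mu$ of these points for which $\Delta=\det(X^\alpha(x_i))$ is non-zero.

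By (2), $\Delta$ is the product of $\varpi^{\sum|\alpha|}$ and the class of a sequence of rational integers of size at most $\mu!\,p_\nu^{6\kappa D\mu}$. These integers are non-zero on a set belonging to the ultrafilter. Hence
\begin{equation}\label{eq:liouville}
v(\Delta)\leq(6\kappa+3)D\mu.
\end{equation}

By Noether normalization \cite[Section 6.1.2]{BGR84}, there are $Y_1,\ldots,Y_\delta\in\mathcal{T}$ of Gauss norm at most $1$ such that $B$ is a finite module over $\Omega\langle Y_1,\ldots,Y_\delta\rangle$, say with generators $b_1,\ldots,b_m$. We subtract from each $Y_j$ its constant term, so that $v(Y_j(x_i))\geq1/(2\kappa)$. By the open mapping theorem, each monomial has a convergent expansion
$$X^\alpha=\sum_{\beta,l}c_{\alpha,\beta,l}\,Y^\beta b_l$$
in $B$, with coefficients bounded independently of $\alpha$. Expand $\Delta$ by multilinearity. The terms in which a pair $(\beta,l)$ is repeated vanish. For $\mu$ distinct pairs, $\sum|\beta|$ is at least a fixed positive multiple of $\mu^{1+1/\delta}$. So there are $c,c'>0$, independent of $D$, with
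$$v(\Delta)\geq c\mu^{1+1/\delta}-c'\mu=(cD^{1+1/\delta}-c')\mu.$$
For large $D$ this contradicts \eqref{eq:liouville}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:main}]
The affinoid domain $B$ has a regular closed point. Completing there, we embed $B$ in $\Omega[[\xi_1,\ldots,\xi_\delta]]$. Let $\mathcal{F}$ be the fraction field of this ring. We consider derivations in the $\mathcal{F}$-span of the $\partial/\partial\xi_j$. The maximal ideal of the point is generated by translates of the coordinates, so the differentials $dt,dz_1,\ldots,dz_6$ span the dual of this space. Moreover $dt\neq0$, as $t$ is not constant and the characteristic is zero.

We claim that there is a derivation $\partial$ with $\partial t=1$ whose field of constants $\mathcal{F}_0$ satisfies
$$\trdeg_{\mathcal{F}_0}\mathcal{F}_0(z_1,\ldots,z_6)\leq1.$$
If $dt$ is not in the span of the $dz_l$, we can take $\partial$ to kill every $z_l$. Otherwise we may assume that $dz_1,\ldots,dz_\delta$ form a basis. Then $z_1,\ldots,z_\delta$ are algebraically independent, so by Lemma \ref{lem:det} they form a transcendence basis of $\Omega(z_1,\ldots,z_6)$. One of the derivations in the dual basis does not kill $t$, and it kills $\delta-1$ of these elements. A multiple of it proves the claim.

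By \eqref{eq:relations}, the vector $w(t)$ lies in a two-dimensional vector space defined over $\Omega(z_1,\ldots,z_6)$. The point of $\PP^3$ that it defines therefore has transcendence degree at most $2$ over $\mathcal{F}_0$. So the monomials of some degree in the coordinates of $w(t)$ are linearly dependent over $\mathcal{F}_0$, and their Wronskian with respect to $\partial$ vanishes.

By the chain rule, this Wronskian is $f(t)$, where $f\in k[[t]]$ is their Wronskian with respect to $d/dt$. By Lemma \ref{lem:trans}, $f$ is a non-zero series. But $f(t)=0$ in $B$, so the non-zero element $f(\varpi X_0)$ of $\Omega\langle X_0\rangle$ has infinitely many zeros in the closed unit disc. This is impossible.
\end{proof}

\section{Arithmetic bounds}

\subsection{A lower bound for the height}
We use two results of Gaudron and R\'emond \cite[Th\'eor\`emes 1.1 and 1.3]{GR14}. Let $(X,\mathcal{L})$ be a polarized abelian variety of dimension $g$ over a number field of degree $d$ embedded in $\C$. Let $\gamma$ be a non-zero period, and let $X_\gamma$ be the smallest abelian subvariety whose tangent space contains $\gamma$. Then, for the norm given by the Riemann form,
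\begin{align}
\|\gamma\|^{-2}&\leq14\,d\max\{1,h_{\mathrm{Fal}}(X),\log\deg_{\mathcal{L}}X\},\label{eq:matrix}\\
(\deg_{\mathcal{L}}X_\gamma)^{1/\dim X_\gamma}&\ll_g d\,\|\gamma\|^2\max\{1,h_{\mathrm{Fal}}(X),\log(d\|\gamma\|^2)\}.\label{eq:period}
\end{align}
Following Masser and W\"ustholz \cite{MW94}, we apply the second bound to a power of $A_s$. It is essential that the resulting estimate is linear in both $d$ and $h$.

\begin{lemma}\label{lem:lower}
For every $s\in\RR$, we have $n\ll d(h+\log d)$.
\end{lemma}

\begin{proof}
We use the notation of Section \ref{sec:ell}. The lattice $\Lambda$ has covolume $1$, so it has a basis $\gamma_1,\ldots,\gamma_4$ with $1\leq\prod\|\gamma_i\|\ll1$. Let $T=\max\|\gamma_i\|^2$. By \eqref{eq:matrix}, we have $1\leq T\ll(dh)^3$. Put $a_i=\lceil T/\|\gamma_i\|^2\rceil$, and give $X=A_s^4$ the polarization $\mathcal{L}=L^{a_1}\boxtimes\cdots\boxtimes L^{a_4}$. The period $\gamma=(\gamma_1,\ldots,\gamma_4)$ satisfies $\|\gamma\|^2\leq8T$.

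Identify $\End_\R(\Lambda\otimes\R)$ with the tangent space of $X$ by $f\mapsto(f\gamma_i)_i$. The period lattice becomes $\End(\Lambda)$, and $\gamma$ becomes the identity. The unit vectors $\gamma_i/\|\gamma_i\|$ have determinant bounded away from zero. So, in terms of the Hilbert--Schmidt norm,
\begin{equation}\label{eq:hs}
\|f\|_{\mathcal{L}}^2=\sum_i a_i\|f\gamma_i\|^2\gg T\|f\|_{\mathrm{HS}}^2.
\end{equation}

By Poincar\'e reducibility, the tangent space of $X_\gamma$ consists of those $f$ with $\sum\alpha_if\gamma_i=0$ whenever $\alpha_i\in\End(A_s)\otimes\Q$ and $\sum\alpha_i\gamma_i=0$. The relations expressing each $e_s\gamma_j$ in the basis show that such an $f$ commutes with $e_s$. The converse holds because $\End(A_s)\otimes\Q=\Q[e_s]$. So this tangent space is $\End_\R(\Lambda_1\otimes\R)\oplus\End_\R(\Lambda_2\otimes\R)$, and $\dim X_\gamma=4$.

The period lattice of $X_\gamma$ consists of the pairs in $\End(\Lambda_1)\oplus\End(\Lambda_2)$ that are compatible with \eqref{eq:glue}. It therefore has index $n^4$ in this sum. The sum is orthogonal for the Hilbert--Schmidt norm, and each summand $\Lambda_i\otimes\Lambda_i^\vee$ has covolume $1$. The degree of $X_\gamma$ is $4!$ times the covolume of its lattice for $\|\cdot\|_{\mathcal{L}}$, so \eqref{eq:hs} gives $\deg_{\mathcal{L}}X_\gamma\gg T^4n^4$. Now \eqref{eq:period} yields
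$$Tn\ll dT\max\{h,\log(8dT)\}\ll dT(h+\log d).\qedhere$$
\end{proof}

\subsection{Local heights}
The differential enters through the following congruence. Traces of endomorphisms are taken on an $\ell$-adic Tate module, with $\ell\neq p$.

\begin{lemma}\label{lem:cong}
Let $s,s'$ be points of $\RR$ in the same good disc, and put $n=n(s)$ and $n'=n(s')$. Suppose that $\bar e_s\neq\bar e_{s'}$. Then $m=\frac12\Tr(\bar u_s\bar u_{s'})$ is an integer with $0\leq m<nn'$, and
$$v(x(s)-x(s'))\leq v\big(n(nn'-m)\big).$$
If $m\neq0$, then there is an isogeny $\bar E_{s'}\to\bar E'_{s'}$ whose degree lies in $m(nn'-m)\,\Q^{\times2}$.
\end{lemma}

\begin{proof}
Write $e,e',u,u'$ for the reductions. The element $uu'u$ is a symmetric element of $\End(\bar E_s)\otimes\Q$, so it is a rational multiple of $u$. Taking traces, and then exchanging the two points, we find
\begin{equation}\label{eq:uuu}
uu'u=mu,\qquad u'uu'=mu'.
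\end{equation}
As $(uu')^2=m\,uu'$, the number $m$ is zero or an eigenvalue of $uu'$, so it is an integer. Positivity of the Rosati involution gives
$$0\leq\Tr\big(ee'(ee')^\dagger\big)=\frac{2m}{nn'},\qquad 0<\Tr\big((e-e')^2\big)=4-\frac{4m}{nn'}.$$

Work over the ring of integers of a sufficiently large finite extension of $F$. Modulo $x(s)-x(s')$, the two abelian schemes and their differentials coincide. By rigidity, \eqref{eq:uuu} already holds on this common reduction. Applying the first identity to the differential and using \eqref{eq:eigen}, we see that $n^2n'-mn$ annihilates it. With the scaling of Section \ref{sec:discs}, the differential is part of a basis. This proves the inequality.

Finally, $y=(1-e')ue'$ lies in $\mathrm{Hom}(\bar E_{s'},\bar E'_{s'})\otimes\Q$. By \eqref{eq:uuu} we have $e'ue'=(m/n')e'$, and so
$$y^\dagger y=n\,e'ue'-(e'ue')^2=\frac{m(nn'-m)}{n'^2}\,e'.$$
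The polarization has the same degree on the two curves, so $y^\dagger$ is the dual of $y$. An integer multiple of $y$ is therefore the required isogeny.
\end{proof}

\begin{lemma}\label{lem:local}
Let $s\in\RR$ with $n>n_0$, and let $\sigma:k(s)\to\C_p$ with $p\leq\infty$. Then $\lambda_\sigma(s)\ll\log n$. If $p\notin P\cup\{\infty\}$ and $\lambda_\sigma(s)\neq0$, then $p\leq nn_0$. If moreover $p\nmid n$, then there are an integer $j$ with $0<jp<nn_0$ and an isogeny $\bar E_{s_0}\to\bar E'_{s_0}$ whose degree lies in $jp(nn_0-jp)\,\Q^{\times2}$.
\end{lemma}

\begin{proof}
We write $s$ for $\sigma(s)$, and we may assume that it lies in $U=U_{\sigma|_k}$.

\emph{Primes outside $P$.} Suppose first that $\bar e_s\neq\bar e_0$. Lemma \ref{lem:cong} with $s'=s_0$ shows that $p$ divides $n(nn_0-m)$ and that $\lambda_\sigma(s)\leq\log(n^2n_0)$. In particular $p\leq nn_0$. If $p\nmid n$, then $nn_0-m=jp$ with $j\geq1$, and $m\neq0$ because $p\nmid nn_0$. The same lemma then provides the isogeny.

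Now suppose that $\bar e_s=\bar e_0$. Comparing denominators on the $\ell$-adic Tate modules, we see that $n$ and $n_0$ have the same prime-to-$p$ part. Hence $p\mid n$. In $\varphi_0(w(t))=\sum a_jt^j$ we have $v(a_j)\geq-j$, and the first non-zero coefficient is a unit of index at most $r$. Its term dominates all the others when $v(t)>r+1$. So Lemma \ref{lem:cris}(1) gives $v(t(s))\leq r+1$, and $\lambda_\sigma(s)\leq(r+1)\log n$.

\emph{Good discs with $p\in P$.} Shrink $U$ so that $v(x)>1/(p-1)$ on it and $\varphi_0(w(t))$ vanishes only at $s_0$. Then $\bar e_s\neq\bar e_0$ by Lemma \ref{lem:cris}(1), and Lemma \ref{lem:cong} gives the bound.

In the next two cases we use the uniformization of the semi-abelian scheme over $\OO_F[[x]]$, which specializes to the uniformization of each fiber \cite[Chapters II and III]{FC90}. Note that $U$ contains $F$-points lying over the generic point of $S$, and the fibers there have endomorphism ring $\Z$.

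\emph{Toric rank one.} The Raynaud extension is an extension of an elliptic scheme $\mathcal{E}$ by $\mathbb{G}_m$, classified by a section $c\in\mathcal{E}(\OO_F[[x]])$. A fiber contains an elliptic curve exactly when its extension splits up to isogeny, that is, when the value of $c$ is torsion. Choose $a\geq1$ with $ac(s_0)=0$. The section $ac$ is not identically zero, and it lies in the formal group, with parameter divisible by $x$. The formal group has no non-zero torsion of valuation greater than $1/(p-1)$. So, after shrinking, $U$ contains no point of $\RR$ other than $s_0$.

\emph{Toric rank two.} Each fiber is the quotient of a fixed torus, with character group $\Z^2$, by a lattice. The lattices are given by a symmetric bimultiplicative pairing
$$q:\Z^2\times\Z^2\longrightarrow F^\times\cdot\OO_F[[x]]^\times.$$
The form $v\circ q_s$ is positive definite and independent of $s$. The endomorphism $u_s$ acts on characters by an integer matrix $\mathbf{u}$ with $q_s(\mathbf{u}\chi,\chi')=q_s(\chi,\mathbf{u}\chi')$. It acts on the space of differentials, which is $\Z^2\otimes\C_p$, by the same matrix. So $\mathbf{u}/n$ is an orthogonal projector of rank one for $v\circ q_s$, whose image contains $\omega_s$. In particular, the entries of $\mathbf{u}$ are $O(n)$. Define $\mathbf{u}_0$ in the same way.

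Let $\chi$ and $\chi_0$ be non-zero columns of $\mathbf{u}$ and $\mathbf{u}_0$. They are multiples of $\omega_s$ and $\omega_{s_0}$ which, suitably scaled, are primitive vectors congruent modulo $x(s)$. So the integer $\det(\chi,\chi_0)=O(n)$ has valuation at least $v(x(s))$. If it is non-zero, then $\lambda_\sigma(s)\ll\log n$.

If it is zero, then $\mathbf{u}/n=\mathbf{u}_0/n_0$. Fix a non-zero $\chi_1\in\Z^2$ killed by $\mathbf{u}_0$. Then
$$q_s(\chi_0,\chi_1)^n=q_s(\mathbf{u}\chi_0,\chi_1)=q_s(\chi_0,\mathbf{u}\chi_1)=1.$$
So the function $f=q(\chi_0,\chi_1)^{n_0}$ is a root of unity at $s$, and $f(s_0)=1$. Roots of unity are discrete in $\C_p$, so $f(s)=1$ if $U$ is small. If $f$ were identically $1$, a multiple of $\mathbf{u}_0$ would be self-adjoint for $q$, and would define a non-scalar endomorphism of every fiber. So $f-1$ has an isolated zero at $s_0$, and this case disappears after shrinking $U$.

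\emph{Archimedean places.} Trivialize the homology over $U$. As in Lemma \ref{lem:count}, there are two independent cycles $\gamma$, with coordinates $O(n)$, such that $\int_\gamma\omega_s=0$. Then $\int_\gamma\omega_{s_0}=O(n|t(s)|)$. Since $\omega_{s_0}$ is reducible, its periods form a lattice in $\C$. So, if $n|t(s)|$ is small enough, both integrals vanish, and the two cycles span $H_1(E'_{s_0},\Q)$. Then $\int_{\gamma_0}\omega_s=0$ for a fixed non-zero $\gamma_0\in H_1(E'_{s_0},\Z)$. By Lemma \ref{lem:trans}, we can shrink $U$ so that $\int_{\gamma_0}\omega$ vanishes only at $s_0$. Hence $|t(s)|\gg1/n$.
\end{proof}

\begin{lemma}\label{lem:conj}
Let $n$ be sufficiently large, and let $p\notin P$ be a prime with $p>n^{1/2}$ and $p\nmid n$. For each $\iota:k\to\C_p$, there are $O(1)$ points $s$ of $\RR$ in $U_\iota$ with $n(s)=n$ and $v(t(s))\geq2/(p-1)$.
\end{lemma}

\begin{proof}
For such a point, $\bar e_s^{\,*}$ is an idempotent of rank $2$ on $H_W$. Choose a surjective linear form $\varphi:H_W\to W$ vanishing on its image. By Lemma \ref{lem:cris}(2), $t(s)$ is a zero of $\varphi(w(t))=\sum a_jt^j$. We have $j!\,a_j\in W$ for all $j$, and one of $a_0,\ldots,a_r$ is a unit. Let $a_i$ be the first unit.

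If $t\neq0$ and $v(t)\geq2/(p-1)$, then $v(a_jt^j)>iv(t)$ for all $j>i$. This is clear for $j<p$, while for $j\geq p>2r$ we have $v(a_jt^j)\geq jv(t)/2$. So the series has at most $r$ zeros in this disc. Since $v(a_j)\geq1$ for $j<i$, each zero has valuation at least $1/r$. Thus each idempotent comes from at most $r$ of our points, and all of our points have $v(t(s))\geq1/r$.

Keep one point for each idempotent. By Lemma \ref{lem:cong}, any two of the remaining points satisfy $v(t(s)-t(s'))\leq\log(n^2)/\log p<4$.

The symmetric elements of $\End(\bar A)\otimes\Q$ form a space of dimension at most $6$. Among our endomorphisms $\bar u_s$, choose a basis $b_1,\ldots,b_a$ of their span. The numbers $z_l=\Tr(\bar u_sb_l)$ are integers between $0$ and $2n^2\leq p^5$. The matrix $(\Tr(b_lb_{l'}))$ is positive definite, so its determinant is a positive integer at most $p^{30}$. Inverting this matrix, we get $\bar e_s^{\,*}=\sum_lz_lM_l$, where the matrices $M_l$ do not depend on $s$ and have entries of valuation at least $-30$. We put $z_l=0$ and $M_l=0$ for $a<l\leq6$, and apply Proposition \ref{prop:main} with $\kappa=\max\{r,30\}$.
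\end{proof}

\subsection{The primes of proximity}
Put $E_1=E_{s_0}$ and $E_2=E'_{s_0}$. Since $s_0\in\RR$, these curves are not isogenous and have no complex multiplication. They may nevertheless have isogenous reductions above a set of rational primes of positive density, for example if they are Galois conjugate. This is why we have kept track of the degree of the isogeny.

For a positive integer $N$, let $\Sigma(N)$ be the set of primes $p$ with the following property. There are a prime $\mathfrak{P}\mid p$ of $\Qal$ of good reduction for $E_1$ and $E_2$, an integer $j$ with $0<jp<N$, and an isogeny $\bar E_1\to\bar E_2$ modulo $\mathfrak{P}$ whose degree lies in $jp(N-jp)\,\Q^{\times2}$. We call such a $\mathfrak{P}$ a \emph{witness} for $(N,j)$.

\begin{lemma}\label{lem:sieve}
We have $\#\Sigma(N)=o(N/\log N)$ as $N\to\infty$.
\end{lemma}

\begin{proof}
The primes that occur with $j>J$ are less than $N/J$. By the prime number theorem, it is therefore enough to treat one fixed value of $j$. We may ignore finitely many primes.

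Let $K$ be a finite Galois extension of $\Q$ over which all conjugates of $E_1$ and $E_2$, and all homomorphisms between them, are defined. Fix an isogeny for each ordered pair of isogenous conjugates, and let $q$ be the product of their degrees and $8j$. Let $\mathcal{Q}$ be a non-empty finite set of large primes $\ell\equiv-1\pmod q$. By quadratic reciprocity, every positive divisor of $q$ is a square modulo such an $\ell$, while $-1$ is not. Put $Q=\prod_{\ell\in\mathcal{Q}}\ell^2$. Let $K_Q$ be generated over $K$ by the $Q$-torsion of all the conjugates, let $G=\Gal(K_Q/\Q)$ and $G_0=\Gal(K_Q/K)$, and let $\chi:G\to(\Z/Q\Z)^\times$ be the cyclotomic character.

For finitely many pairwise non-isogenous elliptic curves without complex multiplication, the adelic Galois image is open in the group of tuples of matrices with equal determinants \cite{Ser72,Lom16}. As the primes in $\mathcal{Q}$ are large, $G_0$ therefore has a subgroup $\Theta$ that maps isomorphically onto $\mathrm{SL}(E_1[Q])$ and acts trivially on $E[Q]$ for every conjugate $E$ not isogenous to $E_1$.

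Let $\eta>0$. We will choose $\mathcal{Q}$, independently of $N$, so that the Frobenius elements of witnesses fill a proportion at most $\eta$ of each coset $\Gamma$ of $G_0$ in $G$. This suffices. Indeed, being a witness depends only on the prime of $K$ below $\mathfrak{P}$, so the set of these elements is stable under conjugation by $G_0$. The union of its $G$-conjugates then has density at most $[K:\Q]\eta$. Chebotarev's theorem, applied to the finitely many conjugacy classes of $G$, bounds the number of primes by $([K:\Q]\eta+o(1))N/\log N$.

Fix $\Gamma$, and let $g\in\Gamma$. Let $f\geq1$ be minimal such that the conjugate $g^fE_1$ is isogenous to $E_1$, and let $\psi:g^fE_1\to E_1$ be the fixed isogeny. Let $f'$ be the order of $g$ in $\Gal(K/\Q)$, which is a multiple of $f$. These depend only on $\Gamma$. Define
$$\rho(g)=\psi\circ g^f\in\mathrm{GL}(E_1[Q]).$$
Then $\det\rho(g)=\deg\psi\cdot\chi(g)^f$. Since $\End(E_1)=\Z$, the power $\rho(g)^{f'/f}$ is a scalar multiple of $g^{f'}$. If $g$ is the Frobenius element at $\mathfrak{P}$, then $\rho(g)$ is induced by the endomorphism $\pi$ of $\bar E_1$ obtained by composing the $p^f$-power Frobenius map with $\bar\psi$.

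For $\tau\in\Theta$ and $b\geq1$, we have
\begin{equation}\label{eq:twist}
(\tau g)^b=\tau\,(g\tau g^{-1})\cdots(g^{b-1}\tau g^{1-b})\,g^b,
\end{equation}
and $g^i\tau g^{-i}$ acts trivially on the $Q$-torsion of every conjugate not isogenous to $g^iE_1$. Taking $b=f$ gives $\rho(\tau g)=\tau\rho(g)$. So on each coset $\Theta g$ the character $\chi$ is constant, and $\rho$ runs once through all matrices of the given determinant. We now distinguish three kinds of witnesses.

\emph{(a) $\bar E_1$ is supersingular.} Take any $\ell\in\mathcal{Q}$. The ratio of the eigenvalues of $g^{f'}$ on $E_1[\ell]$ is a $24$th root of unity. On each coset of $\Theta$, this restricts the trace of $\rho$ modulo $\ell$ to $O([K:\Q])$ values. So these elements fill a proportion $O([K:\Q]/\ell)$ of $\Gamma$.

\emph{(b) No curve $g^aE_1$ is isogenous to $E_2$.} As $\bar E_1$ and $\bar E_2$ are isogenous over $\Fal$, their Frobenius eigenvalues differ by roots of unity in a compositum of two quadratic fields. So the ratios of the eigenvalues of $g^{f'}$ on $E_1[\ell]$ and on $E_2[\ell]$ agree up to inversion and a $24$th root of unity. By \eqref{eq:twist} with $b=f'$, the second ratio is constant on each coset of $\Theta$. We again obtain a proportion $O([K:\Q]/\ell)$.

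\emph{(c) $\bar E_1$ is ordinary, and $g^aE_1$ is isogenous to $E_2$ for some $a\geq0$.} Then there is an isogeny $\bar E_1\to\bar E_2$ of degree $q'p^a$ with $q'\mid q$. Comparing it with the isogeny of the witness, we see that
\begin{equation}\label{eq:norm}
q'jp^{a+1}(N-jp)
\end{equation}
is a norm from the imaginary quadratic field $\End(\bar E_1)\otimes\Q$. Say that $\ell\in\mathcal{Q}$ \emph{obstructs} $g$ if
\begin{itemize}
\item $\chi(g)$ is a quadratic residue and $N-j\chi(g)$ is a quadratic non-residue modulo $\ell$, and
\item $(\Tr\rho(g))^2-4\det\rho(g)$ is zero modulo $\ell$ but not modulo $\ell^2$.
\end{itemize}
If $\ell$ obstructed the Frobenius element of our witness, then the quadratic field would be $\Q(\pi)$ and would ramify at $\ell$, while \eqref{eq:norm} would be a non-residue modulo $\ell$. This is impossible for a norm.

It remains to count the unobstructed elements of $\Gamma$. As $K$ is unramified at the primes in $\mathcal{Q}$, the character $\chi$ is equidistributed on $\Gamma$. Together with the distribution of $\rho$ on cosets of $\Theta$, this shows that the conditions for different $\ell$ are independent. The first condition holds for $(\ell-1)/2$ values of $\chi$ modulo $\ell$ if $\ell\mid N$, and for $\ell/4+O(1)$ values otherwise. So it has probability at least $1/5$, whatever $N$ is.

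When the first condition holds, $\det\rho$ is a non-zero square modulo $\ell$, and the second condition holds for $2(\ell-1)$ traces modulo $\ell^2$. There are fewer than $\ell^6$ matrices modulo $\ell^2$ of the given determinant. Each trace is taken by at least $\ell^3(\ell-1)$ of them, as one sees by choosing the first row with second entry a unit. So the second condition has conditional probability at least $2(\ell-1)^2/\ell^3\geq1/\ell$. The unobstructed elements therefore fill a proportion at most $\prod_{\ell\in\mathcal{Q}}(1-1/(5\ell))$ of $\Gamma$.

The sum of $1/\ell$ over the primes $\ell\equiv-1\pmod q$ diverges. So we can choose $\mathcal{Q}$ to make the three proportions add up to at most $\eta$.
\end{proof}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:split}}

\begin{proof}[Proof of Theorem \ref{thm:split}]
By Section \ref{sec:ell}, it is enough to bound $n$ on $\RR$. Suppose that $s$ runs through a sequence in $\RR$ with $n\to\infty$.

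By Lemma \ref{lem:local}, each term in \eqref{eq:height} is $O(\log n)$, and only $O(n/\log n)$ places of $\Q$ contribute. Hence $h\ll n$. Lemma \ref{lem:count} with $\eps=1/9$ then gives
\begin{equation}\label{eq:degree}
d\ll n^{1/4}.
\end{equation}

We now estimate \eqref{eq:height} again, dividing its terms into three groups.

The first group consists of the terms with $p\in P\cup\{\infty\}$, $p\leq n^{1/2}$ or $p\mid n$. There are $O(n^{1/2})$ such places, so these terms contribute $O(dn^{1/2}\log n)$.

The second group consists of the other non-zero terms with $v(t(\sigma(s)))<2/(p-1)$. They contribute at most
$$d\sum_{p\leq nn_0}\frac{2\log p}{p-1}\ll d\log n.$$

For each remaining non-zero term, Lemma \ref{lem:local} shows that $p\in\Sigma(nn_0)$. Distinct embeddings $\sigma$ with the same restriction to $k$ give distinct points $\sigma(s)$. So, by Lemma \ref{lem:conj}, each prime occurs in $O(1)$ of these terms. By Lemma \ref{lem:sieve}, they contribute $O(\#\Sigma(nn_0)\log n)=o(n)$.

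Together with \eqref{eq:degree}, these bounds give $dh=o(n)$. Lemma \ref{lem:lower} now yields
$$n\ll dh+d\log d=o(n),$$
which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
If $\omega_s$ is reducible, then $A_s$ is isogenous to a product of two elliptic curves. If $s\notin\RR$, then these curves are isogenous or one of them has complex multiplication. The map $S\to\mathcal{A}_2$ has finite fibers and Hodge generic image, so there are finitely many such $s$ by Theorem \ref{thm:zp}. The set $\RR$ is finite by Theorem \ref{thm:split}.
\end{proof}

\end{document}
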